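\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\DeclareMathAlphabet{\cat}{OT1}{cmss}{m}{sl}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{dfn}[equation]{Definition}

\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spin}{Spin}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

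\title{Cohomological invariants of $E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all cohomological invariants of the simply connected group of type $E_7$ over an algebraically closed field of characteristic zero. Besides the Rost invariant there are three generators, each of order 2, in degrees 4, 5 and 7. The last one answers a question of Reichstein and Youssin for this group, and together with the Rost invariant it determines the Killing form. The proof rests on a detection theorem for invariants of triples of quaternion algebras.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A basic problem about an algebraic group $G$ is to list the invariants of $G$-torsors with values in Galois cohomology. For $G$ simple and simply connected, Rost solved it in degrees at most 3: apart from constants there is one generator, the Rost invariant $r_G$. In higher degrees the list is complete for few groups. Among the split simply connected exceptional groups, it is known for $\cat{G}_2$, $\cat{F}_4$ and $\cat{E}_6$, and for $\cat{E}_7$ at odd primes; see \cite{GMS} and \cite{G09}. The next case is $\cat{E}_7$ at the prime 2.

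Reichstein and Youssin \cite{RY} used a finite abelian subgroup of rank 7 to show that this group has essential dimension at least 7. They asked whether bounds of this kind come from cohomological invariants. Chernousov and Serre \cite{CS} obtained such bounds from the Killing form, without producing an invariant in cohomology. The Rost invariant of $\cat{E}_7$ has been studied in detail, for instance in \cite{G01} and recently in \cite{GHZ}, but to our knowledge no invariant of higher degree was known. Theorem \ref{main} gives the complete list, and it contains an invariant of degree 7.

Our method comes from the paper \cite{GM} of Garibaldi and Merkurjev. They study $r_G$ by twisting with central cocycles. Residues show that the result is a cup product, and subgroups of type $\cat{A}$ identify the other factor in terms of the Tits class. We apply this to an unknown invariant of arbitrary degree, in three steps. (1) We twist by the center of a subgroup of type $\cat{A}_1^7$. The leading coefficient of the resulting sum of cup products depends only on the Tits class of that subgroup, which is a triple of quaternion algebras. (2) We show by residues that invariants of such triples are detected on two explicit families (Theorem \ref{triples}). This bounds the invariants of $G$ from above. (3) We attain the bound using the Killing form and the Hessian of the invariant quartic form.

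Let $C=\mu_2$ be the center of $G$. For $s\in F^\times$ and $\xi\in H^1(F,G)$, write $s\cdot\xi$ for the twist of $\xi$ by the class of $s$ in $H^1(F,C)$.

\begin{theorem}\label{main}
Let $G$ be the simply connected group of type $\cat{E}_7$ over an algebraically closed field $k$ of characteristic $0$. The invariants $H^1(*,G)\to H^*(*,\Z/2\Z)$ form an $\F_2$-vector space with basis
\[
1,\quad \beta_3=6r_G,\quad \beta_4,\quad \beta_5,\quad \beta_7,
\]
where $\beta_d$ has degree $d$. For every field $F\supseteq k$ and every $\xi\in H^1(F,G)$:
\begin{enumerate}
\item $\beta_3(\xi)$, $\beta_4(\xi)$ and $\beta_7(\xi)$ are symbols. Write $\pi_3(\xi)$, $\pi_4(\xi)$ and $\pi_7(\xi)$ for the corresponding Pfister forms.
\item $\beta_4(s\cdot\xi)=\beta_4(\xi)+(s)\cup\beta_3(\xi)$, and $\beta_d(s\cdot\xi)=\beta_d(\xi)$ for $d=3,5,7$.
\item The Killing form of the group twisted by $\xi$ is Witt equivalent to $\qf{1}\perp\pi_3(\xi)\perp\pi_7(\xi)$.
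\end{enumerate}
\end{theorem}

The invariants with coefficients in $\Q/\Z$ follow from this and are listed in Corollary \ref{QZ}. We do not treat other base fields, the adjoint group of type $\cat{E}_7$, or $\cat{E}_8$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cohomology and quadratic forms}

\subsection{Notation}
All fields contain $k$. We write $H^d(F)$ for $H^d(F,\Z/2\Z)$ and $(a,b)$ for $(a)\cup(b)$, and we identify a quaternion algebra with its class in $H^2(F)$. The elements of $k^\times$ are squares, so $(a,a)=0$ and $2=0$ in the Witt ring $W(F)$. We put $\pf{a_1,\dots,a_d}=\bigotimes\qf{1,a_i}$ and write $D(q)$ for the set of nonzero values of a form $q$. We use the following facts.

\begin{itemize}
\item[(Q1)] There are surjections $e_d\colon I^d(F)\to H^d(F)$ with kernel $I^{d+1}(F)$, and each symbol is the image of a unique $d$-fold Pfister form \cite{OVV}. The trace transfer from an \'etale algebra preserves $I^d$ and induces the corestriction \cite{EKM}.
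\item[(Q2)] A class in $H^d(F)$ that becomes a symbol over an extension of odd degree is a symbol \cite{Rost}.
\item[(Q3)] If $\pi$ is an anisotropic $d$-fold Pfister form, the kernel of $H^*(F)\to H^*(F(\pi))$ is $e_d(\pi)\cup H^*(F)$ \cite{OVV}.
\item[(Q4)] A nonzero anisotropic form in $I^d(F)$ has dimension at least $2^d$ (Arason--Pfister). If its dimension is less than $2^d+2^{d-1}$, it is similar to a $d$-fold Pfister form \cite{Kar}.
\end{itemize}

\subsection{Invariants}\label{inv.sec}
For an algebraic group $\Gamma$ over $k$, let $\Inv^d(\Gamma)$ be the group of natural transformations $H^1(*,\Gamma)\to H^d(*)$. A \emph{Witt invariant} is a natural transformation to $W(*)$. If a Witt invariant $w$ takes values in $I^d$, then $e_d(w)$ belongs to $\Inv^d(\Gamma)$, and it vanishes if and only if $w$ takes values in $I^{d+1}$.

Two properties of residues are needed \cite[Part 1, \S\S10--12]{GMS}. A class in $H^d(F(\A^n))$ that is unramified along every divisor of $\A^n_F$ comes from $H^d(F)$. The value of an invariant at the generic fiber of a torsor over a smooth $F$-variety is unramified on that variety; if this value comes from $H^d(F)$, then it is also the value at every $F$-point.

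Let $E$ be a finite abelian 2-group and put $\widehat E=\Hom(E,\pm1)$. Every $E$-torsor is a specialization of a Kummer torsor over a split torus, whose generic fiber we call the \emph{generic} $E$-torsor. Taking residues on this torus shows that the invariants of $E$ over any base field $F$ form the algebra
\begin{equation}\label{abelian}
H^*(F)\otimes{\textstyle\bigwedge}\widehat E,
\end{equation}
where $\psi\in\widehat E$ acts by $\eta\mapsto\psi(\eta)\in F^\times/F^{\times2}$; compare \cite[Part 1, \S16]{GMS}.

Consider an orthogonal representation of $E$ over $k$, in which a character $\psi$ has multiplicity $m_\psi$. Its twist by $\eta\in H^1(F,E)$ has Witt class
\begin{equation}\label{twistform}
\sum_{\psi\in\widehat E}m_\psi\qf{\psi(\eta)},
\end{equation}
because the characters with $\psi^2\neq1$ contribute hyperbolic forms. If $\eta$ is generic, the Pfister form $\perp_{\psi\in\widehat E}\qf{\psi(\eta)}$ is anisotropic.

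\subsection{The Rost invariant}
From now on $G$ is as in Theorem \ref{main}. We fix a compatible system of roots of unity in $k$ and identify $H^d(F)$ with the 2-torsion of $H^d(F,\Q/\Z)$. The group $G$ has no invariants of degree 1 or 2, and its invariants with values in $H^3(*,\Q/\Z)$ form a cyclic group of order 12 generated by $r_G$ \cite[Part 2]{GMS}. Hence
\[
\Inv^3(G)=\{0,\beta_3\},\qquad \beta_3:=6r_G\neq0.
\]
The Rost invariant is compatible with twisting \cite[Lemme 7]{Gille}, and on the center it is a cup product with the image of the Tits class \cite[Theorem 1.2]{GM}. A twist of $G$ by $\xi\in H^1(F,G)$ has trivial Tits class, so
\begin{equation}\label{rost.center}
r_G(s\cdot\xi)=r_G(\xi).
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Invariants of triples of quaternion algebras}

\subsection{Tight triples}
For a quaternion algebra $H$, let $n_H=\qf{1}\perp H'$ be its norm form, and for $a\in F^\times$ put $\phi_{H,a}=\qf{a}\perp H'$. We call $a$ a \emph{slot} of $H$ if $H=(a,y)$ for some $y$. This holds if and only if $a\in D(H')$, and if and only if $\phi_{H,a}$ is isotropic.

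By Albert's theorem, the sum of two quaternion algebras is a quaternion algebra if and only if they have a common slot, and if and only if their Albert form is isotropic. The Albert form of $H+(a,b)$ is $\phi_{H,a}\perp b\qf{1,a}$. Therefore
\begin{equation}\label{albert}
H+(a,b)\text{ is a quaternion algebra}\iff b\in D(\phi_{H,a})\cdot D(\qf{1,a}).
\end{equation}

\begin{dfn}
A triple $U=(H,Q_1,Q_2)$ of classes in $H^2(F)$ is \emph{tight} if every linear combination of them is a quaternion algebra. We put $Q_3=Q_1+Q_2$, and we also regard $U$ as a linear map $\F_2^3\to H^2(F)$. The tight triples form a functor $\cU$. We say that $U$ \emph{has a common slot} if $H$, $Q_1$ and $Q_2$ have one. We say that $U$ is \emph{standard} if
\[
U=\bigl((a_1,a_2),\,(a_1,b),\,(a_2,b)\bigr)\quad\text{for some }a_1,a_2,b\in F^\times.
\]
\end{dfn}

If the linear map $U$ is not injective, then $U$ has a common slot by Albert's theorem.

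The seven classes $U(v)$ with $v\neq0$ add up to zero. So we may put
\[
\Sigma(U)=\sum_{v\neq0}n_{U(v)}\in I^3(F),\qquad \sigma(U)=e_3(\Sigma(U)).
\]
This invariant and the formula \eqref{Sigma} below are not new; see \cite{Peyre}, \cite{Siv}, \cite{QT}, and \cite{CGV}, from which we take the word ``tight''.

For $i=1,2,3$, write $H=(x_i,y_i)$ and $Q_i=(x_i,z_i)$. Then $n_H+n_{Q_i}+n_{H+Q_i}=n_H\pf{z_i}$. Adding the three equations gives
\begin{equation}\label{Sigma}
\sigma(U)=(z_1z_2z_3)\cup H.
\end{equation}
In particular $\sigma(U)$ is a symbol. It is zero if $U$ has a common slot, since one can then take $x_1=x_2=x_3$ and $z_3=z_1z_2$. For a standard triple one can take every $z_i=b$, so $\sigma(U)=(a_1)\cup(a_2)\cup(b)$.

Let $\cU_0\subset\cU$ be the subfunctor on which $\sigma$ vanishes. The goal of this section is:

\begin{theorem}\label{triples}
\begin{enumerate}
\item An invariant $\cU\to H^d$ that vanishes on the triples with a common slot and on the standard triples is zero.
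\item An invariant $\cU_0\to H^d$ that vanishes on the triples with a common slot is zero.
\end{enumerate}
\end{theorem}

\subsection{Residues}
For a closed point $P$ of $\A^1_F$, let $F_P\simeq F(P)((z))$ be the completion of $F(x)$ at $P$. Let $U(x)\in\cU(F(x))$. If its three classes are unramified at $P$, then over $F_P$ the triple $U(x)$ is extended from a triple $U(P)$ over $F(P)$. The extension $F_P/F(P)$ preserves indices and is injective on cohomology. So $U(P)$ is tight, and it belongs to $\cU_0$ if $U(x)$ does.

\begin{lemma}\label{path}
Let $\iota$ be an invariant of $\cU$ or of $\cU_0$, and let $U(x)$ be a triple over $F(x)$ in its domain. Suppose that $\iota(U(x))$ vanishes over $F_P$ for each $P$ at which $U(x)$ is ramified. Then $\iota(U(x))$ comes from $H^d(F)$, and it equals $\iota(U(P))$ for each rational point $P$ at which $U(x)$ is unramified.
\end{lemma}

\begin{proof}
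Over each $F_P$, the class $\iota(U(x))$ is either zero or extended from $\iota(U(P))$. So all its residues vanish, and it is constant. Its value can be read off over $F_P$.
\end{proof}

We say that $U$ is \emph{connected} to $U'$ if there is a tight triple $U(x)$, unramified at $0$ and $1$, such that $U(0)=U$, $U(1)=U'$, and $U(x)$ has a common slot over $F_P$ whenever it is ramified at $P$. Lemma \ref{path} applied to $\sigma$ shows that $U(x)$ then lies in $\cU_0$ as soon as $U$ does. Hence an invariant of $\cU$ or $\cU_0$ that vanishes on the triples with a common slot takes the same value on connected triples.

To locate ramification we use the following standard fact. If $q$ is a form over $F$, and $m\in D(q_{F(x)})$ has odd valuation at $P$, then $q$ is isotropic over $F(P)$.

\begin{lemma}\label{move}
Let $q$ be an anisotropic form of dimension at least $2$, let $q_0$ be its restriction to a hyperplane, and let $c,c'\in D(q)$. There are $c(x),c'(x)\in D(q_{F(x)})$, units at $0$ and $1$, such that
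\[
c(x)c'(x)=cc',\qquad c(0)=c,\qquad c(1)\in D(q_0),\qquad c'(1)\in D(q).
\]
\end{lemma}

\begin{proof}
Choose a plane containing vectors $w$ and $w'$ with $q(w)=c$ and $q(w')=c'$. It contains a nonzero vector $w_0$ of the hyperplane. Put $c(x)=q((1-x)w+xw_0)$ and $c'(x)=cc'/c(x)$. A product of three values of a binary form is again a value, so $c'(x)$ and $c'(1)$ are represented by the plane.
\end{proof}

\subsection{Reduced triples}
Call a tight triple \emph{reduced} if it has the form
\begin{equation}\label{reduced}
U=\bigl(H,\,(a_1,b),\,(a_2,b)\bigr),\quad\text{where $a_1$ and $a_2$ are slots of $H$.}
\end{equation}

\begin{lemma}\label{reduce}
A tight triple without a common slot is connected, in two steps, to a reduced triple.
\end{lemma}

\begin{proof}
Let $b$ be a common slot of $Q_1$ and $Q_2$, and put $\phi=\phi_{H,b}$. This form is anisotropic, since $b$ is not a slot of $H$. By \eqref{albert} we can write $Q_i=(b,c_i)$ with $c_i\in D(\phi)$ for $i=1,2,3$, and then $(b,c_1c_2c_3)=0$. Conversely, over any extension of $F$, three values $c_i$ of $\phi$ that satisfy this equation define a tight triple.

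Apply Lemma \ref{move} to $\phi$, its subform $H'$, and the values $c_1,c_3$. Leaving $c_2$ fixed, we obtain a tight triple over $F(x)$. If it is ramified at $P$, then $c_1(x)$ has odd valuation at $P$. So $\phi$ is isotropic over $F_P$, and $b$ is a common slot there. Thus $U$ is connected to a triple with $c_1\in D(H')$. The same step with $c_2,c_3$ achieves $c_2\in D(H')$ and leaves $c_1$ unchanged.
\end{proof}

Consider a triple of the form \eqref{reduced} and put $a=a_1a_2$. The only linear combination that is not automatically a quaternion algebra is $H+(a,b)$. By \eqref{albert}, the triple is tight if and only if
\begin{equation}\label{mm}
b=mm'\quad\text{with }m\in D(\phi_{H,a}),\ m'\in D(\qf{1,a}).
\end{equation}
In that case
\begin{equation}\label{sigma.red}
\sigma(U)=(m)\cup H.
\end{equation}
Indeed, write $m=a\alpha^2+y$, where $y$ is a value of $H'$. If $y\neq0$, then $am$ is a value of $\qf{1,ay}$, so $Q_3=(a,am)=(y,am)$. If $y=0$, then $am$ is a square and $Q_3=0$. In both cases \eqref{Sigma} applies with $z_1=z_2=b$ and $z_3=am$, and $(a)\cup H=0$.

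\begin{lemma}\label{three}
Let $U$ be as in \eqref{reduced}, and suppose that $a$ is also a slot of $H$. Then $U$ has a common slot or is connected to a standard triple.
\end{lemma}

\begin{proof}
If $H$ is split, $b$ is a common slot. Otherwise $H'$ is anisotropic. Apply Lemma \ref{move} to $H'$, the hyperplane orthogonal to a vector representing $a_2$, and the values $a_1,a$. We get slots $a_1(x)$ and $a(x)$ of $H_{F(x)}$ such that $a_1(x)a_2a(x)$ is a square. So $\bigl(H,(a_1(x),b),(a_2,b)\bigr)$ is tight. Where it is ramified, $H$ splits and $b$ is a common slot. At $x=1$ the form $H'$ contains $\qf{a_1(1),a_2}$. Hence $H=(a_1(1),a_2)$ and the triple is standard.
\end{proof}

\begin{proof}[Proof of Theorem \ref{triples}]
Let $\iota$ be the invariant. By Lemma \ref{reduce} it suffices to evaluate it on a reduced triple $U$. Write $b=mm'$ as in \eqref{mm}. We keep $H,a_1,a_2$ fixed and replace $b$ by $b(x)=m(x)m'(x)$, where $m(x)$ and $m'(x)$ are values of $\phi_{H,a}$ and $\qf{1,a}$ over $F(x)$. The resulting triple $U(x)$ is tight. If it is ramified at $P$, then $m(x)$ or $m'(x)$ has odd valuation at $P$. In the second case $a$ is a square in $F_P$, so $Q_3$ splits and there is a common slot over $F_P$.

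(1) Move the vectors representing $m$ and $m'$ along lines, so that $m(0)=m$, $m'(0)=m'$ and $m(1)=m'(1)=a$. If $m(x)$ has odd valuation at $P$, then $a$ is a slot of $H$ over $F_P$, and $\iota(U(x))$ vanishes over $F_P$ by Lemma \ref{three}. Lemma \ref{path} gives $\iota(U)=\iota(H,0,0)=0$.

(2) Here $m\in D(n_H)$ by \eqref{sigma.red}, so $m$ is a common value of $\phi_{H,a}$ and $n_H$. So is $a_1$, as both forms contain $H'$. These two common values give two isotropic vectors of the 8-dimensional form $\phi_{H,a}\perp-n_H$. By Witt's theorem, one is carried to the other by a product of an even number of reflections. Moving the axes of the reflections along lines joins this product to the identity by a rational curve. We obtain a common value $m(x)$ of $\phi_{H,a}$ and $n_H$ over $F(x)$, with $m(0)=m$ and $m(1)=a_1$. Choose $m'(x)$ with $m'(0)=m'$ and $m'(1)=1$.

If $m(x)$ has odd valuation at $P$, then $H$ splits over $F_P$ and $b(x)$ is a common slot. So $U$ is connected to $(H,0,(a_1,a_2))$. This triple has a common slot, and therefore $\iota(U)=0$.
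\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The subgroup of type $\cat{A}_1^7$}

\subsection{Reduction of torsors}
Fix a maximal torus $T$ of $G$, and let $V$ be the irreducible representation of dimension 56. A root and the roots orthogonal to it give a subgroup $\SL_2\cdot\Spin_{12}$. Under it, $V$ is the sum of $k^2\otimes k^{12}$ and a half-spin representation. Let $M\supset T$ be the preimage in this subgroup of the image of $\SO_4^3$ in $\SO_{12}/\mu_2$.

The group $M$ is a central product of seven copies of $\SL_2$. Under it, $V$ is the sum of seven modules $k^2\otimes k^2\otimes k^2$, and the seven triples of factors that occur are the lines of a Fano plane. We index the factors by the nonzero vectors $v\in\F_2^3$ accordingly. Since $V$ is faithful,
\[
M=\SL_2^7\big/\bigl\{\bigl((-1)^{\lambda(v)}\bigr)_v \ :\ \lambda\colon\F_2^3\to\F_2\text{ linear}\bigr\}.
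\]
Its center $Z$ is isomorphic to $\mu_2^4$. Let $z_v\in Z$ be the element $-1$ of the factor $v$. The product $z_0$ of all seven $z_v$ acts on $V$ as $-1$, so it generates $C$.

\begin{lemma}\label{odd}
Each $\xi\in H^1(F,G)$ comes from $M$ over some extension of $F$ of odd degree.
\end{lemma}

\begin{proof}
The class $\xi$ comes from the normalizer of $T$. The Weyl group permutes the 63 pairs $\pm\alpha$ of roots transitively, with stabilizer the Weyl group of $\cat{A}_1\times\cat{D}_6$. So, after an extension of odd degree, $\xi$ comes from $\SL_2\cdot\Spin_{12}$.

A cocycle in this group defines a central simple algebra of degree 12 with an orthogonal involution of trivial discriminant. One component of its Clifford algebra is split, because the half-spin representation in $V$ is a representation of $\SL_2\cdot\Spin_{12}$. By a theorem of Qu\'eguiner-Mathieu and Tignol \cite[\S3]{QT}, such an algebra with involution is an orthogonal sum of three algebras of degree 4 whose involutions have trivial discriminant. Such a decomposition gives a rational point on the twist of $\SO_{12}/\SO_4^3=(\SL_2\cdot\Spin_{12})/M$.
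\end{proof}

We have $M/Z=\PGL_2^7$. A family of seven quaternion algebras lifts to $H^1(F,M)$ if and only if its image in $H^2(F,Z)$ vanishes, that is, if and only if its Brauer classes depend linearly on $v$. So we have a surjection
\begin{equation}\label{toU}
H^1(F,M)\to\cU(F),\qquad \xi\mapsto U_\xi,
\end{equation}
whose fibers are the orbits of $H^1(F,Z)$ \cite[I.5.7]{Serre}. The triple $U_\xi$ records the Tits class of the twisted form of $M$.

\subsection{Two finite subgroups}
Let $i,j\in\SL_2$ be the usual generators of the quaternion group, with $i$ diagonal. We define two elementary abelian subgroups of $\PGL_2^7$.

The group $\bar A$ consists of the elements $(j^{\epsilon}i^{\lambda(v)})_v$, where $\epsilon\in\F_2$ and $\lambda$ is linear. Its torsors give exactly the triples with a common slot.

The group $\bar B$ is $(\Z/2\Z)^3$, with basic characters $\psi_1,\psi_2,\psi_3$, which we write additively. Identify $\F_2^3$ with the second exterior power of its character group, using the basis $\psi_1\wedge\psi_2$, $\psi_1\wedge\psi_3$, $\psi_2\wedge\psi_3$. Write each $v\ne0$ as $\psi\wedge\psi'$, and map $g\in\bar B$ to $i^{\psi(g)}j^{\psi'(g)}$ in the factor $v$. The torsors under $\bar B$ give exactly the standard triples.

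Let $A$ and $B$ be the preimages of $\bar A$ and $\bar B$ in $M$. In both cases, the commutator of two lifts to $\SL_2^7$ is a vector of signs that depends linearly on $v$. So $A$ and $B$ are abelian. By Kummer theory, torsors under $\bar A$ and $\bar B$ lift to $A$ and $B$. Since both groups contain $Z$, we conclude:
\begin{equation}\label{images}
\begin{aligned}
\xi\in H^1(F,M)\text{ comes from }A&\iff U_\xi\text{ has a common slot},\\
\xi\in H^1(F,M)\text{ comes from }B&\iff U_\xi\text{ is standard}.
\end{aligned}
\end{equation}

The elements of $A$ with $\epsilon=0$ lie in $T$ and have square 1. There are $2^7$ of them, so they form the group $T[2]$. The element $n=(j,\dots,j)$ inverts $T$, and $n^2=z_0$. Thus
\[
A=\langle T[2],n\rangle\simeq\Z/4\Z\times(\Z/2\Z)^6.
\]

A nontrivial element of $\bar B$ is trivial in exactly one factor $v$, so its lifts have square $z_0z_v$. These seven elements of $Z$ are distinct and different from $1$ and $z_0$. Hence
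\begin{equation}\label{B}
B\simeq(\Z/4\Z)^3\times\Z/2\Z\qquad\text{and}\qquad Z=B^2\times C.
\end{equation}
We complete $\psi_1,\psi_2,\psi_3$ to a basis $\psi_1,\dots,\psi_4$ of $\widehat B$.

\subsection{Twisting by the center}

\begin{proposition}\label{detect}
Suppose that $\iota\in\Inv^d(M)$ restricts to zero on $A$.
\begin{enumerate}
\item If $\iota$ also restricts to zero on $B$, then $\iota=0$.
\item $\iota(\xi)=0$ whenever $\sigma(U_\xi)=0$.
\item The restriction of $\iota$ to $B$ is a multiple of $\psi_1\psi_2\psi_3$ in $\bigwedge\widehat B$. In particular, $\iota=0$ unless $d=3$ or $4$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove (1) and (2) together. For (1) let $\xi$ range over all $M$-torsors, and for (2) over those with $U_\xi\in\cU_0$. Either family is stable under $H^1(*,Z)$.

Choose an isomorphism $Z\simeq\mu_2^4$. For fixed $\xi$ over $F$, the map $s\mapsto\iota(s\cdot\xi)$ is an invariant of $Z$ over $F$. By \eqref{abelian},
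\[
\iota(s\cdot\xi)=\sum_{I\subseteq\{1,2,3,4\}}(s_I)\cup\iota_I(\xi),\qquad (s_I):=\prod_{l\in I}(s_l),
\]
with unique coefficients $\iota_I(\xi)\in H^*(F)$. By uniqueness they are functorial in $\xi$, and $\iota_\emptyset=\iota$. Expanding $\iota(s's\cdot\xi)$ in two ways gives
\[
\iota_I(s\cdot\xi)=\sum_{I'\supseteq I}(s_{I'\setminus I})\cup\iota_{I'}(\xi).
\]

Suppose that $\iota$ is not zero on our family, and choose $I$ maximal such that $\iota_I$ is not zero on it. Then $\iota_I(s\cdot\xi)=\iota_I(\xi)$. By \eqref{toU}, $\iota_I$ is an invariant of $\cU$ in case (1) and of $\cU_0$ in case (2). By \eqref{images} it vanishes on the triples with a common slot, and in case (1) also on the standard triples. Theorem \ref{triples} gives $\iota_I=0$, a contradiction.

For (3), let $\eta$ be a $B$-torsor with $\psi_l(\eta)$ trivial for some $l\le3$. Its triple has a common slot, so $\iota(\eta)=0$. Hence every monomial in the restriction of $\iota$ contains $\psi_1$, $\psi_2$ and $\psi_3$. The last assertion follows from (1).
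\end{proof}

By Lemma \ref{odd}, the restriction $\Inv^d(G)\to\Inv^d(M)$ is injective. So Proposition \ref{detect} applies to invariants of $G$.

\begin{corollary}\label{beta3}
We have $\beta_3(\xi)=\sigma(U_\xi)$ for every $M$-torsor $\xi$. For every $G$-torsor $\xi$, the class $\beta_3(\xi)$ is a symbol.
\end{corollary}

\begin{proof}
An $A$-torsor reduces to $T[2]\subset T$ over an extension of degree at most 2, and there it becomes trivial as a $G$-torsor. So $2r_G$ vanishes on $A$, and hence so does $\beta_3$. As $\beta_3\neq0$, Proposition \ref{detect} shows that its restriction to $B$ is $\psi_1\psi_2\psi_3$. The invariant $\sigma$ has the same restrictions to $A$ and $B$, so the two agree on $M$. The second claim follows from \eqref{Sigma}, Lemma \ref{odd} and (Q2).
\end{proof}

We write $\pi_3$ for the Witt invariant given by the 3-fold Pfister form of $\beta_3$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
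\section{The root system and an upper bound}

Let $\Lambda_r\subset\Lambda_w$ be the root and weight lattices, with roots of square-length 2. The character group of $T[2]$ is $\Lambda_w/2\Lambda_w$. The characters trivial on $C$ form the subspace
\[
\bar\Lambda=\Lambda_r/2\Lambda_w,
\]
which has dimension 6. The scalar product induces a nondegenerate alternating form on it. Let $\tau\in\widehat A$ be the character with kernel $T[2]$. Since $A^2=C$, we have $\widehat A/\F_2\tau=\bar\Lambda$.

\begin{lemma}\label{mod2}
The $63$ pairs of roots map bijectively onto the nonzero elements of $\bar\Lambda$. The $28$ pairs $\pm\mu$ of weights of $V$ are distinct modulo $2\Lambda_w$.
\end{lemma}

\begin{proof}
Nonzero vectors of $\Lambda_w$ have square-length at least $3/2$, so no root lies in $2\Lambda_w$. Let $\mu,\mu'$ be two roots, or two weights of $V$, that are congruent modulo $2\Lambda_w$. After a change of sign their scalar product is nonnegative. Then $(\mu-\mu')/2\in\Lambda_w$ has square-length at most 1, so $\mu=\mu'$.
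\end{proof}

Choose a symplectic basis $x_1,y_1,x_2,y_2,x_3,y_3$ of $\bar\Lambda$. Let $\gamma_l\in\bigwedge^{2l}\bar\Lambda$ be the $l$-th elementary symmetric function of $x_1y_1$, $x_2y_2$, $x_3y_3$. The product $\tau\gamma_l$ is a well-defined element of $\bigwedge\widehat A$.

\begin{proposition}\label{bound}
For $d\geq4$, the group $\Inv^d(G)$ is zero unless $d=4,5$ or $7$, and in those degrees it has order at most $2$. An invariant of degree $4$ restricts to zero on $A$. A nonzero invariant of degree $5$ or $7$ restricts to $\tau\gamma_2$ or $\tau\gamma_3$, respectively.
\end{proposition}

\begin{proof}
The restriction $\omega\in\bigwedge^d\widehat A$ of an invariant of $G$ is fixed by the normalizer of $A$ in $G$. Conjugation by $g\in T$ fixes $T[2]$ and sends $n$ to $g^2n$. Taking $g$ with $g^4=1$, we obtain all the automorphisms $\psi\mapsto\psi+\lambda(\psi)\tau$ of $\widehat A$, where $\lambda$ is a linear form on $\bar\Lambda$. Such an automorphism sends $\omega$ to $\omega+\tau\,\partial_\lambda\omega$, where $\partial_\lambda$ is the contraction. So every contraction kills the image of $\omega$ in $\bigwedge^d\bar\Lambda$, and this image is zero. Hence $\omega=\tau\omega_1$ with $\omega_1\in\bigwedge^{d-1}\bar\Lambda$.

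Every element of $T$ is a square, so each element of the Weyl group has a lift that commutes with $n$. Thus $\omega_1$ is fixed by the Weyl group. By Lemma \ref{mod2}, the reflections act on $\bar\Lambda$ as all the symplectic transvections, and these generate the symplectic group. The transvection along $x_l$ adds $x_l\,\partial\omega_1/\partial y_l$ to $\omega_1$. So every monomial of $\omega_1$ that contains $y_l$ also contains $x_l$, and in the same way the converse holds. Therefore $\omega_1$ is a polynomial in the three products $x_ly_l$. It is symmetric in them, so it is $0$ or some $\gamma_l$.

By Proposition \ref{detect}, restriction to $A$ is injective for $d\geq5$, and its kernel has order at most 2 for $d=4$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Hessian of the quartic form}

To construct invariants we use an auxiliary vector and then show by residues that the result does not depend on it. Rost's invariant of degree 5 for $\Spin_{12}$ is also defined through an auxiliary choice; see \cite{G09}.

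\subsection{The quartic form}
Let $J$ be an Albert algebra, with norm $N$, adjoint $\#$, trace $\mathrm T$ and quadratic trace $\mathrm S(x)=\mathrm T(x^\#)$. On $V_J=F\oplus J\oplus J\oplus F$ consider the form
\[
\Delta(\alpha,x,y,\beta)=(\alpha\beta-\mathrm T(x,y))^2+4\alpha N(y)+4\beta N(x)-4\mathrm T(x^\#,y^\#).
\]
For the Albert algebra over $k$, this is the $G$-invariant quartic form on $V$, and $F_4=\Aut(J)$ is a subgroup of $G$. In general $V_J$ is the twist of $V$ by the class $\xi_J\in H^1(F,G)$ that comes from $J$. Put $v_t=(0,1,0,t/4)$, so that $\Delta(v_t)=t$.

We use the following description of the orbits \cite{Haris}, \cite{G01}.

\begin{itemize}
\item[(V1)] Let $X\subset V$ be the open set where $d\Delta\neq0$. Then $G$ is transitive on each fiber of $\Delta\colon X\to\A^1$. The hypersurface $\Delta=0$ is irreducible and meets $X$.
\item[(V2)] The stabilizer of $v_0$ is the semidirect product of $F_4$ and a unipotent group.
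\item[(V3)] The stabilizer of $(1,0,0,1)$ is the derived group $E_6$ of a Levi subgroup $L$ of $G$.
\end{itemize}

Each Albert algebra $J$ determines a 3-fold Pfister form $q_3(J)$ and a 5-fold Pfister form $q_5(J)$. The restriction of $\mathrm S$ to the space $J_0$ of elements of trace zero has Witt class $q_3(J)+q_5(J)$ \cite[Part 1, \S22]{GMS}. Moreover $3r_G(\xi_J)=e_3(q_3(J))$, because $F_4\subset G$ has Rost multiplier 1.

A \emph{pair} $(\xi,v)$ over $F$ is a $G$-torsor $\xi$ with a vector $v$ of the twisted space $V_\xi$ such that $\Delta(v)\neq0$. Let $\Gamma$ be the stabilizer of the line through $(1,0,0,1)$. It acts on this line by a character $\chi\colon\Gamma\to\mu_4$ with kernel $E_6$. By (V1), pairs up to isomorphism and scaling of $v$ are classified by $H^1(F,\Gamma)$. The image of a pair under $\chi$ is $\Delta(v)^{\pm1}\in F^\times/F^{\times4}$.

\begin{lemma}\label{F4}
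If $(\xi,v)$ is a pair and $\Delta(v)$ is a square, then $\xi$ comes from $F_4$. In particular $3r_G(\xi)$ is a symbol.
\end{lemma}

\begin{proof}
The $\Gamma$-torsor reduces to $\chi^{-1}(\mu_2)=E_6\times C$, which lies in $L$. As $L/E_6\simeq\gm$, the class $\xi$ comes from $E_6$. It therefore comes from $F_4\times\mu_3$, where $\mu_3$ is the center of $E_6$ \cite[\S3]{G01}. This $\mu_3$ lies in the central torus $\gm$ of $L$, so it can be dropped by Hilbert's Theorem 90.
\end{proof}

\subsection{A Witt invariant of pairs}
Let $(\xi,v)$ be a pair and put $\delta=\Delta(v)$. Let $h_v$ be the quadratic part of the polynomial $u\mapsto\Delta(v+u)$ on $V_\xi$. It is nondegenerate, as the proof of Lemma \ref{value} will show. Let $K$ be the \'etale algebra $F[z]/(z^2-\delta)$, and write $\sqrt\delta$ for the class of $z$. By Lemma \ref{F4} there is a unique 3-fold Pfister form $\rho$ over $K$ with $e_3(\rho)=3r_G(\xi)_K$. Define
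\begin{equation}\label{Theta}
\Theta(\xi,v)=\qf{\delta}h_v+\Tr_{K/F}\bigl(\pf{\sqrt\delta}\,\rho\bigr)\in W(F).
\end{equation}
Scaling $v$ multiplies $\delta$, $\sqrt\delta$ and $h_v$ by squares from $F$. So $\Theta$ is a Witt invariant of $\Gamma$.

\begin{lemma}\label{value}
For every Albert algebra $J$ over $F$ and every $t\in F^\times$,
\[
\Theta(\xi_J,v_t)=\pf{t}\,q_5(J)\in I^6(F).
\]
\end{lemma}

\begin{proof}
Expanding $\Delta$ at $v_t$ gives
\[
h_{v_t}(\alpha,x,y,\beta)=\bigl(t\alpha/4-\mathrm T(y)\bigr)^2-4\mathrm S(y)+t\,\mathrm S(x)+4\beta\,\mathrm T(x).
\]
The first two terms give $\qf{1}\perp\mathrm S\simeq\qf{1,1}\perp\mathrm S|_{J_0}$. The last two give the sum of $\qf{t}\mathrm S|_{J_0}$ and a hyperbolic plane. So $h_{v_t}$ is nondegenerate. By (V1), the same is true of every $h_v$ with $\Delta(v)\ne0$. The first summand of \eqref{Theta} is $\pf{t}(q_3(J)+q_5(J))$.

Next, $\rho=q_3(J)_K$, while $\Tr_{K/F}\qf{1}=\pf{t}$ and $\Tr_{K/F}\qf{\sqrt t}$ is hyperbolic. So the second summand is $\pf{t}q_3(J)$.
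\end{proof}

\begin{proposition}\label{indep}
Let $w$ be a Witt invariant of $G$ and let $1\le d\leq5$. Suppose that $\Theta(\xi,v)+w(\xi)$ belongs to $I^d$ for all pairs. Then $e_d(\Theta(\xi,v)+w(\xi))$ does not depend on $v$, and so it defines an element of $\Inv^d(G)$.
\end{proposition}

\begin{proof}
Fix $\xi$ over $F$ and let $v$ be the generic point of the affine space $V_\xi$. There is a tautological $\Gamma$-torsor over the complement of the hypersurface $\Delta=0$. So our class in $H^d(F(V_\xi))$ is unramified on this complement. By \S\ref{inv.sec}, it suffices to show that it is also unramified along the hypersurface. The completed local ring there is $R=\kappa[[t]]$, with $t=\Delta(v)$, and $v\in X_\xi(R)$.

The map $\Delta\colon X\to\A^1$ is smooth and has the section $t\mapsto v_t$. By (V1), the orbit map $G\times\A^1\to X$ of this section is surjective and smooth. Hence its stabilizer is a smooth affine group scheme $\mathcal S$ over $\A^1$, and $\mathcal S$ contains the constant group $F_4$. The isomorphisms from the split torsor with the vector $v_t$ to $(\xi,v)$ form an $\mathcal S$-torsor over $R$.

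By Hensel's lemma, this torsor is determined by its special fiber. By (V2), the special fiber comes from $H^1(\kappa,F_4)$. Therefore $(\xi,v)\simeq(\xi_J,v_t)$ over $R$ for some Albert algebra $J$ over $\kappa$. By Lemma \ref{value}, $\Theta(\xi,v)$ lies in $I^6(\kappa((t)))$. As $d\le5$, our class equals $e_d(w(\xi))$ over $\kappa((t))$. It is extended from $\kappa$, so its residue is zero.
\end{proof}

\begin{lemma}\label{onA}
Let $\xi$ be induced by the generic $A$-torsor. For a suitable $v$, the class $\Theta(\xi,v)$ is represented by an anisotropic form of dimension $56$.
\end{lemma}

\begin{proof}
By Lemma \ref{mod2}, the eigenspaces of $T[2]$ in $V$ are the 28 planes $V_\mu\oplus V_{-\mu}$. On each of them, $n$ exchanges the two weight lines and has square $-1$. So $V$ is a sum of 56 distinct characters of $A$, each with square $\tau$. An eigenvector $u$ in the plane of the highest and lowest weights has the form $(\alpha,0,0,\beta)$ with $\alpha\beta\neq0$. We may scale it so that $\Delta(u)=1$. Let $\psi$ be its character.

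Let $\eta$ be the generic $A$-torsor. The twist of the line $ku$ is spanned by a vector $v=cu$, where $c$ lies in a separable closure and $\delta=c^4$. The square class of $\delta$ is $\tau(\eta)$. Over $K$ the torsor $\eta$ reduces to $T[2]$, so $\xi_K$ is trivial and $\rho$ is hyperbolic.

Multiplication by $c^{-1}$ identifies $V_\xi$ with the twist of $V\otimes\psi^{-1}$. The form $h_u$ is $A$-invariant on $V\otimes\psi^{-1}$, and
\[
h_v(x)=c^2h_u(x)=\delta\, h_u(c^{-1}x).
\]
So $\Theta(\xi,v)=\qf{\delta}h_v$ is the twist of $(V\otimes\psi^{-1},h_u)$. The characters of $V\otimes\psi^{-1}$ are 56 distinct elements of $\widehat A$, and \eqref{twistform} completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusion of the proof of Theorem \ref{main}}

By Proposition \ref{bound}, the first assertion of the theorem will follow once we construct a nonzero invariant in each of the degrees 4, 5 and 7.

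\subsection{Degree 4}
The form $\Theta$ has even dimension, and $G$ has no invariants of degree 1 or 2. Apply Proposition \ref{indep} with $w=0$ and $d=1,2,3$ in turn. It shows that $\Theta$ takes values in $I^3$ and that $e_3(\Theta)=\epsilon\beta_3$ for some $\epsilon\in\{0,1\}$. By the same proposition,
\[
\beta_4:=e_4(\Theta+\epsilon\pi_3)
\]
is an invariant of $G$.

The twist $s\cdot\xi$ has the same space $V_\xi$, with $\Delta$ replaced by $s^2\Delta$. This does not change $\qf{\delta}h_v$ or $K$, and it replaces $\sqrt\delta$ by $s\sqrt\delta$. By \eqref{rost.center} it does not change $\rho$ or $\pi_3$. Hence
\[
\Theta(s\cdot\xi,v)-\Theta(\xi,v)=\pf{s}\Tr_{K/F}\bigl(\qf{\sqrt\delta}\rho\bigr).
\]
By (Q1), the image under $e_3$ of the transfer on the right is the corestriction of $3r_G(\xi)_K$, which is $6r_G(\xi)$. So
\begin{equation}\label{cup}
\beta_4(s\cdot\xi)=\beta_4(\xi)+(s)\cup\beta_3(\xi).
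\end{equation}
Taking $s$ to be an indeterminate, we see that $\beta_4\neq0$.

The invariant $\beta_4$ restricts to zero on $A$ by Proposition \ref{bound}. By Lemma \ref{odd}, Proposition \ref{detect}(2) and Corollary \ref{beta3}, it vanishes on every torsor on which $\beta_3$ vanishes. By (Q3) it follows that $\beta_4(\xi)=(c)\cup\beta_3(\xi)$ for some $c\in F^\times$. This is a symbol. Let $\pi_4$ be the corresponding Witt invariant.

\subsection{Degree 5}
The Witt invariant $\Theta+\epsilon\pi_3+\pi_4$ takes values in $I^5$. By Proposition \ref{indep},
\[
\beta_5:=e_5(\Theta+\epsilon\pi_3+\pi_4)
\]
is an invariant of $G$. The forms $\pi_3$ and $\pi_4$ are hyperbolic on torsors coming from $A$. The anisotropic form of Lemma \ref{onA} has dimension $56<64$, so by (Q4) it does not lie in $I^6$. Hence $\beta_5\neq0$.

By \eqref{abelian} we have $\beta_5(s\cdot\xi)=\beta_5(\xi)+(s)\cup\iota(\xi)$ for some $\iota\in\Inv^4(G)=\{0,\beta_4\}$. Twisting twice shows that $\iota(s\cdot\xi)=\iota(\xi)$. By \eqref{cup}, $\iota=0$.

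\subsection{Degree 7}
Let $\mathcal K(\xi)$ be the Killing form of the twisted Lie algebra. It does not change when $\xi$ is replaced by $s\cdot\xi$. We compute it on $A$ and on $B$ using \eqref{twistform}. The computation on $A$ is of the kind used in \cite{CS}.

The group $A$ acts on the Lie algebra of $T$ by $\tau$, with multiplicity 7. On the sum of the root spaces of $\pm\alpha$, it acts by the two characters in $\widehat A$ that lie above the class of $\alpha$ in $\bar\Lambda$. By Lemma \ref{mod2}, every nontrivial element of $\widehat A$ occurs with odd multiplicity, and the trivial character does not occur. So for the generic $A$-torsor, $\mathcal K+\qf{1}$ is the class of an anisotropic 7-fold Pfister form.

A root that is trivial on $Z$ lies in the lattice spanned by the roots of $M$, so it is a root of $M$. Hence the characters of $B$ on the orthogonal complement of the Lie algebra of $M$ are nontrivial on $Z$. They are trivial on $C$, so by \eqref{B} they have order 4 and contribute nothing. Each factor of $M$ contributes the pure part of the norm form of its quaternion algebra. So $\mathcal K+\qf{1}=\Sigma(U)$ on $B$.

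The Witt invariant $\mathcal K+\qf{1}$ has even rank, so it takes values in $I^3$. Its image under $e_3$ is nonzero on $B$, so it is $\beta_3$. Therefore
\[
w:=\mathcal K+\qf{1}+\pi_3
\]
takes values in $I^4$. As $w(s\cdot\xi)=w(\xi)$, equation \eqref{cup} excludes $e_4(w)=\beta_4$. So $e_4(w)=0$. On the generic $A$-torsor, $w$ is an anisotropic 7-fold Pfister form. By Proposition \ref{bound}, $e_5(w)=0$ and then $e_6(w)=0$, while
\[
\beta_7:=e_7(w)
\]
is a nonzero invariant. It is unchanged by central twists.

The class $w(\xi)$ is represented by a form of dimension $133+1+8<192$. By (Q4), it is similar to a 7-fold Pfister form $\pi_7(\xi)$, possibly hyperbolic. So $\beta_7(\xi)$ is a symbol, and $w+\pi_7$ is a Witt invariant with values in $I^8$. Since $\Inv^d(G)=0$ for all $d\geq8$, it takes values in $\bigcap_d I^d=0$. This proves assertion (3) and finishes the proof of Theorem \ref{main}.\qed

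%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concrete formulas}

\subsection{Values on the finite subgroups}
An invariant of $G$ is determined by its restrictions to $A$ and $B$. Propositions \ref{detect} and \ref{bound} give the following table.
\[
\begin{array}{c|cccc}
 &\beta_3&\beta_4&\beta_5&\beta_7\\ \hline
A&0&0&\tau\gamma_2&\tau\gamma_3\\
B&\psi_1\psi_2\psi_3&\psi_1\psi_2\psi_3\psi_4&0&0
\end{array}
\]
In particular, $\beta_7$ restricts to the top exterior class of the abelian subgroup $A$ of rank 7.

\begin{example}
Let $\psi\in\widehat A$ lie above the class of a root $\alpha$. Then $\ker\psi$ centralizes a maximal torus of the subgroup $\SL_2$ attached to $\alpha$. So it lies in a Levi subgroup of type $\cat{D}_6$, and the $G$-torsors it induces come from $\Spin_{12}$. The element $\tau\gamma_2$ is nonzero modulo $\psi$, so $\beta_5$ is nonzero on $\Spin_{12}$. That group has exactly one nonzero invariant of degree 5, due to Rost \cite{G09}. Thus Rost's invariant extends to $G$.
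\end{example}

\begin{example}
Let $G_\xi$ be the twist of $G$ by $\xi$. Its Rost invariant vanishes on the center. Under the twisting bijection $H^1(F,G_\xi)\simeq H^1(F,G)$, the map $\beta_4-\beta_4(\xi)$ is an invariant of $G_\xi$. By \eqref{cup}, its restriction to $H^1(F,C)$ is the cup product with $\beta_3(\xi)$. This is an analogue in degree 4 of \cite[Theorem 1.2]{GM}, with $\beta_3(\xi)$ in the role of the Tits class. In particular $(s)\cup\beta_3(\xi)=0$ for every $s$ in the kernel of $H^1(F,C)\to H^1(F,G_\xi)$.
\end{example}

\subsection{Coefficients in $\Q/\Z$}

\begin{corollary}\label{QZ}
The invariants of $G$ of positive degree with values in $H^*(*,\Q/\Z)$ form the group
\[
(\Z/12\Z)\,r_G\oplus(\Z/2\Z)\,\beta_4\oplus(\Z/2\Z)\,\beta_5\oplus(\Z/2\Z)\,\beta_7.
\]
\end{corollary}

\begin{proof}
An invariant is determined by its value on a versal torsor, so it has finite order. By the norm residue isomorphism theorem, the invariants killed by a prime $p$ are those with values in $H^*(*,\Z/p\Z)$. For $p\geq5$ there are none of positive degree, since every $G$-torsor splits over an extension of degree prime to $p$. For $p=3$ they are the multiples of $4r_G$ \cite{G09}. Degree 3 is Rost's theorem. By Theorem \ref{main}, it remains to show that $\beta_4$, $\beta_5$ and $\beta_7$ are not divisible by 2.

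Let $\iota$ be an invariant of positive degree. A $G$-torsor coming from $A$ splits over an extension of degree at most 2, so $2\iota$ vanishes on $A$. Hence $2\iota$ is neither $\beta_5$ nor $\beta_7$. Likewise $\iota(s\cdot\xi)-\iota(\xi)$ vanishes over $F(\sqrt s)$, so $2\iota$ is unchanged by central twists. By \eqref{cup}, $2\iota\neq\beta_4$.
\end{proof}

\end{document}
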